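\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{thmV}{Theorem V}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\K}{\mathcal K}\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\pol}{pol}
\newcommand{\few}{P_{\mathrm{few}}}

\title[Spectral projectors on flat tori]{Spectral projectors on flat three-dimensional tori\\ down to the eigenvalue scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Germain and Rydin Myerson conjectured the size of the $L^2$ to $L^p$ norm of the spectral projector on a window $(\lambda-\delta,\lambda+\delta)$ of a flat torus, for $\delta\geq\lambda^{-1}$. On a general three-dimensional torus and for $p>4$, earlier results stop near $\delta=\lambda^{-1/2}$. We prove the conjecture, with $\epsilon$-loss and on every such torus, for all $\delta\geq \lambda^{-1}$ if $p\leq5$ or $p=\infty$, and for $\delta\geq\lambda^{-3/4}$ if $p\geq6$. The main step is a sharp bound for the number of lattice points in a thin tube around an arbitrary real ellipse. We deduce it from the recently proved height inequality of Vojta by transferring the problem to function fields, using Mori's bend-and-break method.
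\end{abstract}

\maketitle

\section{Introduction}

Let $Q(x)=x^TAx$ be a positive definite quadratic form on $\R^3$ with real coefficients, and let $\Delta_Q=Q(\partial_1,\partial_2,\partial_3)$ act on $\mathbb T^3=\R^3/\Z^3$. The Laplacian of every flat three-dimensional torus has this form. The case $Q(x)=|x|^2$ is the \emph{square torus}.

\subsection{The conjecture in dimension 3}
For $\lambda\geq 2$ and $\lambda^{-1}\leq\delta\leq1$, let $P_{\lambda,\delta}$ be the orthogonal projector on the frequencies in
\[
\A=\{k\in\Z^3:\ |\sqrt{Q(k)}-\lambda|<\delta\}.
\]

\begin{conjA}[Germain--Rydin Myerson \cite{GM}]
For $p\geq2$, and apart from boundary cases,
\[
\|P_{\lambda,\delta}\|_{L^2\to L^p}\lesssim(\lambda\delta)^{\frac12-\frac1p}+\lambda^{1-\frac3p}\delta^{\frac12}.
\]
\end{conjA}

It holds \emph{with $\epsilon$-loss} if it is true with an extra factor $C_\epsilon\lambda^\epsilon$ for every $\epsilon>0$. For $p=\infty$, this is the lattice point estimate
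\begin{equation}\label{count}
\#\A\lesssim_\epsilon\lambda^{2+\epsilon}\delta .
\end{equation}

\subsection{Known results in dimension 3}
\begin{itemize}
\item The case $\delta=1$ is Sogge's theorem \cite{Sogge}.
\item For $p\leq4$, the conjecture with $\epsilon$-loss follows from $\ell^2$ decoupling \cite{BD,GM}. Pezzi \cite{Pezzi} removed the loss for $\delta\geq\lambda^{-1+\kappa}$.
\item On the square torus, \eqref{count} follows from the divisor bound. For general $Q$ it was known for $\delta>\lambda^{-85/158}$, by Guo \cite{Guo}.
\item The exponent $p=6$, which governs resolvent estimates, was studied by Bourgain--Shao--Sogge--Yao \cite{BSSY} and Hickman \cite{Hickman}. They reached $\delta$ slightly below $\lambda^{-1/3}$.
\item Germain, Rydin Myerson and Pezzi \cite{GMP} proved the conjecture for all $p$ when $\delta>\lambda^{-1/2+\kappa}$, and went further for $p<5$ and $p>49$. On general tori, their results for $p>4$ require \eqref{count}, which they leave as an open problem for $\delta\le\lambda^{-85/158}$.
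\end{itemize}

\subsection{New results}
No Diophantine condition is imposed on $Q$ in what follows.

\begin{thm}[General torus]\label{main}
Let $Q$ be any positive definite real ternary form and let $\lambda^{-1}\leq\delta\leq1$. Conjecture A holds with $\epsilon$-loss in each of the following cases:
\begin{enumerate}
\item[(i)] $2\leq p\leq5$;
\item[(ii)] $p=\infty$;
\item[(iii)] $6\leq p<\infty$ and $\delta\geq\lambda^{-3/4}$.
\end{enumerate}
If $p<5$ and $\delta\geq\lambda^{-1+\kappa}$ for a fixed $\kappa>0$, it holds without loss.
\end{thm}

Part (ii) is the case $d=3$ of the following statement.

\begin{thm}[Thin shells]\label{shell}
If $Q$ is a positive definite real quadratic form in $d\geq2$ variables and $\lambda^{-1}\leq\delta\leq1$, then
\[
\#\{k\in\Z^d:\ |\sqrt{Q(k)}-\lambda|<\delta\}\lesssim_{Q,\epsilon}\lambda^{d-1+\epsilon}\delta .
\]
\end{thm}

For $d\geq5$ this is known from the work of G\"otze \cite{Gotze}. For $d=2$ it says that any flat torus has $O(n^\epsilon)$ eigenvalues in $[n,n+1]$. Both theorems rest on the next one, which compares a tube around an ellipse with a centered box of the same volume.

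\begin{thm}[Tubes around ellipses]\label{tube}
Let $N\geq2$, $L\in GL_N(\R)$, $c\in\R^N$ and $n\in\R$, with $|L|,|L^{-1}|,|c|,|n|\leq B$ for some $B\geq 2$. Write $Lx+c=(\ell_1(x),\dots,\ell_N(x))$. Then the number of $k\in\Z^N$ such that
\[
|\ell_1(k)^2+\ell_2(k)^2-n|\leq1,\qquad|\ell_i(k)|\leq1\quad(3\leq i\leq N)
\]
is $\lesssim_{N,\epsilon}B^\epsilon\,\#\{v\in\Z^N:|Lv|\leq1\}$.
\end{thm}

The arithmetic input is the following case of Vojta's conjecture \cite{Vojta}.

\begin{thmV}[{\cite[Theorem A]{OAI}}]
Let $W$ be a smooth, geometrically integral projective variety over $\Q$, with canonical class $K_W$ and an ample class $\mathcal L$. For every $\epsilon>0$ one has $h_{K_W}(w)\leq\epsilon h_{\mathcal L}(w)+O(1)$ for all $w\in W(\Q)$ outside a proper Zariski closed subset.
\end{thmV}

This result appears in a 2026 preprint. We take its statement from \cite[Theorem $V_0$]{ZZ} and use it as a black box, once, in Lemma \ref{negative}. All our theorems depend on it, and the constants are ineffective.

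The closest earlier use of Theorem V is by Zhang and Zhang \cite{ZZ}, who bound eigenfunctions of the square two-dimensional torus. They work on exact lattice circles, where factorization in $\Z[i]$ is available. As they do, we use ultrafilters and generic points of fiber powers; fiber powers as a source of uniformity go back to \cite{CHM}. Blowing up a diagonal to turn Vojta's inequality into a counting statement is an idea of McKinnon \cite{McK}. Viewing limits of heights as classes of moving curves comes from the globally valued fields of Ben Yaacov and Hrushovski.

\subsection{Organization of the paper}
Vojta's inequality confines the points of a thin tube to unknown subvarieties, and the difficulty is to control these. We avoid classifying them. If one of them had many points, the analogous tube over a function field would contain a large algebraic family of solutions.

\emph{Section \ref{sec:ff}} shows that such families do not exist.

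\emph{Section \ref{sec:heights}} carries out the transfer and proves Theorems \ref{tube} and \ref{shell}.

\emph{Section \ref{sec:caps}} counts caps with many points and differences with many representations.

\emph{Section \ref{sec:tri}} turns bounds on differences into $L^p$ bounds beyond the decoupling exponent $p=4$.

\emph{Section \ref{sec:proof}} proves Theorem \ref{main}, and \emph{Section \ref{sec:other}} treats dimension two.

\subsection{Limitations of the different methods}
We do not prove all of Conjecture A.

\emph{The trilinear argument} gives a weak $L^6$ bound of the conjectured size. For $5<p<6$ and $\delta<\lambda^{-1/2}$, one would have to improve on it at intermediate heights.

\emph{The tube estimate} ignores the position of the ellipse. This is wasteful for long differences of lattice points, and it causes the restriction $\delta\geq\lambda^{-3/4}$ in (iii).

\section{Notations}
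We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. The notation $X\gg Y$ means $X\geq CY$ for a large constant $C$, and $X\lessapprox Y$ means $X\lesssim_\epsilon\lambda^\epsilon Y$ for all $\epsilon>0$. Constants may depend on $Q$ and $p$. We set $Q(x,y)=x^TAy$ and
\[
H=\lambda\delta\in[1,\lambda],
\]
so that $|Q(k)-\lambda^2|\leq3H$ on $\A$.

We use a classical fact of Blichfeldt: if the lattice points of a convex body affinely span the space, their number is $\lesssim$ its volume divided by the covolume of the lattice.

Given an invertible matrix $L$, a vector $c$ and an invertible scalar $r$ over some ring, we put $\ell(x)=Lx+c$ and define the tuple
\begin{equation}\label{defg}
g(x)=\Big(\ell_1^2+\ell_2^2-r^2,\ \frac{\ell_1}r,\ \frac{\ell_2}r,\ \ell_3,\dots,\ell_N,\ \text{the entries of }L^{-1}\Big).
\end{equation}

\section{Counting points in a tube: function fields}\label{sec:ff}

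Let $S$ be a smooth connected projective curve over an algebraically closed field $\F$ of odd characteristic. For a tuple $f$ of rational functions and $v\in S$, let $\pol_vf\geq0$ be the largest order of a pole of an entry of $f$ at $v$. Take $L,c,r$ over $\F(S)$.

An integer point of a real tube is bounded at each finite place, while $g$ is bounded at the real place. The next proposition concerns the same alternative on $S$, with an error $E$.

\begin{prop}\label{ff}
Let $E=\sum e_vv$ be an effective divisor, and let
\[
\mathcal M=\{k\in\F(S)^N:\ \min(\pol_vk,\pol_vg(k))\leq e_v\text{ for all }v\}.
\]
Then $\mathcal M$ is a closed subset of a finite-dimensional vector space, and
\[
\dim\mathcal M\leq N(3\deg E+1)+\#\{\text{distinct poles of }r\}.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Fixing leading coefficients.}
If $\pol_vg(k)\leq e_v$, then $k=L^{-1}(\ell(k)-c)$ satisfies $\pol_vk\leq2e_v+\pol_vr+\pol_vc$. Hence $\mathcal M$ lies in the finite-dimensional space $V$ defined by these last inequalities. Within $V$ it is cut out by closed conditions at finitely many places.

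Let $z_\pm=\ell_1(k)\pm\sqrt{-1}\,\ell_2(k)$ and $M_v=\pol_vr$. Call $v$ \emph{active} for $k$ if $\pol_vg(k)\leq e_v<2M_v$. At an active place, $z_+z_-$ and $r^2$ have the same leading term. The orders $-M_\pm$ of $z_\pm$ therefore satisfy
\[
M_++M_-=2M_v,\qquad M_\pm\leq M_v+e_v .
\]
Split $\mathcal M$ into finitely many constructible sets on which the active places and these orders are constant. On each set, fix the leading coefficient of $z_+$, and hence of $z_-$, at every active place. This is at most one condition per pole of $r$.

It remains to show that each resulting fiber $\mathcal M'$ has dimension at most $N(3\deg E+1)$. Since $\dim H^0(S,\mathcal O(3E))\leq3\deg E+1$, it suffices to prove the following: if $k^\infty\in V\setminus\{0\}$ represents a point at infinity of the projective closure of $\mathcal M'$, then $\pol_vk^\infty\leq3e_v$ for all $v$.

\emph{Step 2. Going to infinity.}
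By curve selection, there is a point $k$ of $\mathcal M'$ over the valued field $\Omega=\F((t))$ whose norm in $V\otimes\Omega$ is $\Lambda>1$ and whose leading term in $t$ is a nonzero multiple of $k^\infty$. Fix $v$ and a uniformizer $s$, and write $e=e_v$, $M=M_v$. The coefficients of the expansions of $k$ and $\ell_i(k)$ in $\Omega((s))$ have absolute value at most $\Lambda$. Equality holds exactly where the corresponding coefficient of $k^\infty$, respectively of $(Lk^\infty)_i$, is nonzero.

If $\pol_vk\leq e$, we are done. Otherwise $\pol_vg(k)\leq e$. Then $L^{-1}$ and $(Lk^\infty)_i$, $i\geq3$, have poles of order at most $e$. So it suffices to show that
\begin{equation}\label{claim}
\text{a coefficient of $z_\pm$ of absolute value $\Lambda$ has exponent at least $-3e/2$.}
\end{equation}
If $2M\leq e$, this is clear, since $\pol_vz_\pm\leq M+e$.

\emph{Step 3. Active places.}
Write $z_\pm=\zeta_\pm s^{-M_\pm}F_\pm$, where $\zeta_\pm\in\F^\times$ by Step 1 and $F_\pm=\sum_{i\geq0}F_{\pm,i}s^i$ with $F_{\pm,0}=1$. Since $\pol_v(z_+z_--r^2)\leq e$, the coefficients of $F_+F_-$ of index less than $2M-e$ belong to $\F$.

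Suppose that $|F_{+,j}|=\Lambda$ or $|F_{-,j}|=\Lambda$, and let $\varrho=\max_{\pm,\,i\geq1}|F_{\pm,i}|^{1/i}>1$. As all coefficients are bounded by $\Lambda$, this maximum exists and is attained only for $i\leq j$. Let $j_\pm\geq0$ be the largest $i$ with $|F_{\pm,i}|=\varrho^i$. Then $1\leq j_++j_-\leq2j$.

In the coefficient of index $j_++j_-$ of $F_+F_-$, the term $F_{+,j_+}F_{-,j_-}$ is strictly larger than all the others. That coefficient thus has absolute value $\varrho^{j_++j_-}>1$, and it is not in $\F$. Hence $2j\geq2M-e$, and $j-M_\pm\geq-3e/2$. This is \eqref{claim}.
\end{proof}

\section{The approach by heights and bend-and-break}\label{sec:heights}

\subsection{Reduction to a small box}
We will prove the following special case of Theorem \ref{tube}.

\begin{prop}\label{small}
Fix $N$ and $C$. If $L,c,r$ are real, $r\geq2$ and $|L|,|c|,r\leq B$, then
\[
\#\{k\in\Z^N:|g(k)|\leq C\}\lesssim_{N,C,\epsilon}B^\epsilon .
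\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{tube}]
Take a reduced basis $(b_i)$ of $\Z^N$ for the norm $|Lv|$, so that $|L\sum x_ib_i|\sim\sum|x_i||Lb_i|$ and $|b_i|\lesssim B^2$. Let $M_i=\lceil|Lb_i|^{-1}\rceil$. The sublattice with basis $(M_ib_i)$ has index $\prod M_i\sim\#\{v:|Lv|\leq1\}$. Parametrize each of its cosets by $\Z^N$ using this basis. The new data have size $B^{O(1)}$ and satisfy $|L^{-1}|\lesssim1$. If $n\leq4$, each coset has $O(1)$ solutions. Otherwise apply Proposition \ref{small} with $r=\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shell}]
Fix $k_3,\dots,k_d$ in one of $O(\lambda^{d-2})$ ways, and complete the square in $|Q(k)-\lambda^2|\leq3H$. By Theorem \ref{tube} with $N=2$, there are $\lessapprox H$ choices for $(k_1,k_2)$.
\end{proof}

\subsection{Generic points}
Assume that Proposition \ref{small} fails. Then there are $B_\nu\to\infty$ and data $L_\nu,c_\nu,r_\nu$ whose solution sets $\Sigma_\nu$ have at least $B_\nu^\epsilon$ elements, for a fixed $\epsilon>0$. The solutions are $O(B_\nu)$, since $g$ includes the entries of $L^{-1}$. After increasing $C$, we may therefore round the data to multiples of $\lceil B_\nu\rceil^{-10}$.

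Fix a nonprincipal ultrafilter on the indices $\nu$. Limits and the words ``almost all'' refer to it. Let $\K$ be the field of sequences of rationals of logarithmic height $O(\log B_\nu)$, modulo equality for almost all $\nu$. The data define $L,c,r$ over $\K$.

A \emph{family} is a sequence of subsets $\Sigma_\nu'\subset\Sigma_\nu$. Its \emph{points} are the elements of $\K^N$ given by sequences $P_\nu\in\Sigma'_\nu$. It is \emph{large} if, for some $\eta>0$, we have $\#\Sigma'_\nu\geq B_\nu^\eta$ for almost all $\nu$.

Let $Z\subset\mathbb A^N_\K$ be an irreducible subvariety of least dimension $d$ that contains all points of some large family. Clearly $d\geq1$.

\begin{lem}\label{generic}
The points of any large family on $Z$ are Zariski dense in $Z$. Moreover, for every countable subfield $\K_0\subset\K$, one of these points annihilates no polynomial over $\K_0$ other than those vanishing on $Z$.
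\end{lem}

\begin{proof}
Suppose that the points lie in finitely many proper irreducible subvarieties of $Z$. Then for almost all $\nu$, the set $\Sigma'_\nu$ lies in the union of their $\nu$-th specializations, as one sees by choosing a counterexample for each $\nu$. One of these subvarieties then carries a large family, against the minimality of $d$.

For the second statement, list the polynomials $G_1,G_2,\dots$ over $\K_0$ that do not vanish on $Z$. Choose $P_\nu\in\Sigma'_\nu$ so as to maximize the largest $i\leq\nu$ with $(G_1\cdots G_i)_\nu(P_\nu)\neq0$. By density, this $i$ tends to infinity along the ultrafilter.
\end{proof}

In particular $Z$ is geometrically irreducible. Number the coordinates so that $x_1,\dots,x_d$ is a transcendence basis of $\K(Z)$. By generic smoothness, we can find:
\begin{itemize}
\item an algebra $R=\Q[\tau_1,\dots,\tau_a]\subset\K$ that contains the entries of $L,L^{-1},c,r,r^{-1}$ and is \'etale over a polynomial ring $\Q[\tau_1,\dots,\tau_e]$;
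\item a model $Z_R\subset\mathbb A^N_R$ of $Z$ and a polynomial $\Delta\in R[x]$, nonzero on $Z$, such that $Z^\circ=Z_R\setminus\{\Delta=0\}$ is \'etale over $\mathbb A^d_R$ via $(x_1,\dots,x_d)$.
\end{itemize}

By minimality, there is a family on $Z$ with at least $B_\nu^{2N\eta}$ elements, for some $\eta>0$, on which $\Delta_\nu\neq0$. For each of its elements $P$, only $O(\log B_\nu)$ primes divide the numerator of $\Delta_\nu(P)$ or the denominator of some $\tau_{i,\nu}$. Hence some prime $q_\nu\in[B_\nu^\eta,2B_\nu^\eta]$ does neither for at least half of the elements. We keep the most popular residue class modulo $q_\nu$. The result is a large family $\Sigma'$ on $Z$ such that
\begin{equation}\label{cong}
\begin{gathered}
\text{the elements $P$ of $\Sigma_\nu'$ are all congruent modulo $q_\nu$,}\\
\text{and the numbers $\tau_{i,\nu}$ and $1/\Delta_\nu(P)$ are $q_\nu$-integral.}
\end{gathered}
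\end{equation}

\subsection{The fiber power}
Let $J\geq2$ be an integer, to be chosen last. Let $U$ be the $J$-fold fiber power of $Z^\circ$ over $R$. It is a smooth irreducible affine variety over $\Q$. Its coordinate ring is generated by the $\tau_i$, the vectors $x^{(1)},\dots,x^{(J)}$, and the functions $1/\Delta(x^{(j)})$. The form
\[
\omega=d\tau_1\wedge\dots\wedge d\tau_e\wedge\bigwedge_{j\leq J}\bigwedge_{i\leq d}dx_i^{(j)}
\]
is a nowhere vanishing section of $K_U$.

Using Lemma \ref{generic} $J$ times, choose points $P^{(1)},\dots,P^{(J)}$ of $\Sigma'$ whose first $d$ coordinates are jointly algebraically independent over $R$. Together with the $\tau_i$, they define points $w_\nu\in U(\Q)$ for almost all $\nu$. This sequence is \emph{generic}: any given proper closed subset of $U$ misses $w_\nu$ for almost all $\nu$. In particular $U$ is geometrically integral.

Put $g^{(j)}=g(x^{(j)})$. By Hironaka's theorem, $U$ has a smooth projective compactification $W$ on which $(1:f)$ extends to a morphism to projective space, for each of the tuples $f=\tau_i$, $x^{(j)}$, $g^{(j)}$ and $(x^{(j)},g^{(j)})$. Let $(f)_\infty$ be the pullback of the hyperplane at infinity, and set
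\[
\Pi=\sum_{i\leq a}(\tau_i)_\infty,\qquad
D=\sum_{j\leq J}\Big[(x^{(j)})_\infty+(g^{(j)})_\infty-(x^{(j)},g^{(j)})_\infty\Big].
\]
Since $y+y'-\max(y,y')=\min(y,y')$, the divisor $D$ is effective. For the same reason, if $\psi:S\to W$ is a curve meeting $U$, then the multiplicity of $\psi^*D$ at $v$ is
\begin{equation}\label{mult}
\sum_j\min\big(\pol_v\psi^*x^{(j)},\ \pol_v\psi^*g^{(j)}\big).
\end{equation}

For a divisor $X$ on $W$, or on a smooth projective model dominating $W$, define
\[
\gamma(X)=\lim_\nu h_X(w_\nu)/\log B_\nu .
\]
This is finite, additive, and compatible with pullback and linear equivalence. By genericity it is nonnegative on effective divisors, and hence on pseudo-effective ones. We have
\begin{equation}\label{gammas}
\gamma(\Pi)=C_0,\qquad\gamma(D)=0,
\end{equation}
where $C_0=\sum_i\lim_\nu h(\tau_{i,\nu})/\log B_\nu$ \emph{does not depend on $J$}. To see the second equality, write
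\[
h_D(w_\nu)=\sum_j\sum_v\min\big(\log^+|P_\nu^{(j)}|_v,\ \log^+|g(P^{(j)}_\nu)|_v\big)+O(1),
\]
with $v$ running over the places of $\Q$. The first entry of the minimum vanishes at the finite places, and the second is bounded at the real place.

\subsection{The canonical height is negative}

\begin{lem}\label{negative}
We have $\gamma(K_W)\leq-(J-2)\eta$.
\end{lem}

\begin{proof}
Consider the $(J-1)d$ functions $x_i^{(j)}-x_i^{(1)}$ with $i\leq d$ and $j\geq2$. One of them, say $y$, has the largest $q_\nu$-adic absolute value at $w_\nu$ for almost all $\nu$. By \eqref{cong}, this value is at most $1/q_\nu$. Let $(y_l)$ be the list consisting of $\tau_1,\dots,\tau_e$, of $x_1^{(1)},\dots,x_d^{(1)}$, of $y$, and of the quotients of the other differences by $y$. All the $y_l(w_\nu)$ are $q_\nu$-integral, and
\[
\omega=\pm y^{(J-1)d-1}\bigwedge_l dy_l .
\]

Let $W'\to W$ be a smooth projective birational model on which every $y_l$ is a morphism to $\mathbb P^1$. Give $K_W$ and $K_{W'}$ adelic metrics $\|\cdot\|_v$ and $\|\cdot\|'_v$ that come from smooth models at all but finitely many primes. Regular forms pull back to regular forms, so $\|\omega\|_v'\leq C_v\|\omega\|_v$, with $C_v=1$ for all but finitely many $v$.

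Since $q_\nu\to\infty$, all the varieties and maps involved have good reduction at $q_\nu$. By \eqref{cong}, $w_\nu$ is a $q_\nu$-integral point of $U$, so $\|\omega(w_\nu)\|_{q_\nu}=1$. On the other hand, the $y_l$ are regular at the reduction of $w_\nu$ in $W'$, so $\|\omega(w_\nu)\|'_{q_\nu}\leq q_\nu^{-(J-2)}$.

The canonical heights are $-\sum_v\log\|\omega\|_v$ and $-\sum_v\log\|\omega\|'_v$, up to $O(1)$. We conclude that $\gamma(K_{W'})\geq\gamma(K_W)+(J-2)\eta$. Theorem V and genericity give $\gamma(K_{W'})\leq0$.
\end{proof}

\subsection{Bend-and-break}
We use two results from algebraic geometry.
\begin{itemize}
\item[(a)] A divisor on a smooth complex projective variety is pseudo-effective if it has nonnegative degree on every irreducible curve meeting a fixed dense open set \cite[Theorem 0.2]{BDPP}.
\item[(b)] Let $\phi:S\to W$ map a smooth projective curve of genus $g_S$ to a smooth projective variety, in any characteristic, and let $E\subset S$ be a finite subscheme. The scheme of maps that agree with $\phi$ on $E$ has dimension at least $-\deg\phi^*K_W+(1-g_S-\deg E)\dim W$ at $\phi$. This is Mori's estimate; see \cite{Mori} and \cite[II.1.7]{Kollar}.
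\end{itemize}

\begin{lem}\label{psef}
The divisor $K_W+2\Pi+(\dim W+3JN)D$ is pseudo-effective.
\end{lem}

\begin{proof}
By (a), it suffices to show that it has nonnegative degree on every $\phi:S\to W_{\mathbb C}$ meeting $U$, where $S$ is smooth, connected and projective. Spread out $\phi$, $U\subset W$ and the morphisms $(1:f)$ over a finitely generated ring, and reduce at a suitable closed point. This preserves degrees and genus. So we may work over an algebraically closed field $\F$ of odd positive characteristic.

Let $E=\phi^*D$. Let $T$ be an irreducible component through $\phi$, of maximal dimension, of the scheme in (b). Shrink $T$ so that all its members meet $U$. For $\psi\in T$ we have $\psi^*D\geq E$, and the two degrees are equal. Hence $\psi^*D=E$.

Let $\pi_i=\deg\phi^*(\tau_i)_\infty$. Maps $S\to\mathbb P^1$ of degree $\pi_i$ are determined by their zeros, their poles and a scalar, so they form a space of dimension at most $2\pi_i+1$. The subset $T'\subset T$ on which $\psi^*\tau_i=\phi^*\tau_i$ for all $i$ therefore satisfies
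\[
\dim T'\geq\dim T-2\deg\phi^*\Pi-a .
\]

On $T'$, the pullbacks of $L,c,r$ to $\F(S)$ are fixed. A member $\psi$ of $T'$ is determined by the $J$ vectors $\psi^*x^{(j)}$, and these depend algebraically on $\psi$. By \eqref{mult}, each of them belongs to the set $\mathcal M$ of Proposition \ref{ff}. Let $\sigma$ be the number of distinct poles of $\phi^*r$. We obtain
\[
-\deg\phi^*K_W+(1-g_S-\deg E)\dim W-2\deg\phi^*\Pi-a\leq J(3N\deg E+N+\sigma).
\]

Finally, apply this to the composition of $\phi$ with a high power of the Frobenius morphism. All degrees are multiplied by the same large factor, while $g_S$ and $\sigma$ do not change. Dividing by this factor and passing to the limit proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Lemma \ref{psef} and \eqref{gammas} give $\gamma(K_W)\geq-2C_0$. This contradicts Lemma \ref{negative} once $(J-2)\eta>2C_0$.
\end{proof}

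\section{Counting caps and differences}\label{sec:caps}

\subsection{Caps with many points}
As in \cite{GMP}, cover the shell by finitely overlapping caps of dimensions $\sim\sqrt H\times\sqrt H\times\delta$. Each contains $\lesssim H$ lattice points. The \emph{rank} of a cap is the dimension of the affine span of its lattice points.

\begin{prop}\label{caps}
If $b\gg1+\lambda\delta^2$, the caps with $\sim b$ lattice points contain $\lessapprox H^3b^{-2}$ lattice points in total.
\end{prop}

\begin{proof}
Such caps have rank $1$ or $2$, since they lie in boxes of volume $\sim\lambda\delta^2$. There are $\lesssim(H/b)^3$ of rank $2$, by \cite[Proposition 3.1]{GMP}. We show that there are $\lessapprox H^3b^{-4}$ of rank $1$, which is the order suggested in \cite[Section 3]{GMP}.

The points of such a cap lie on a line with primitive direction $u$, where $|u|\lesssim\sqrt H/b$. Two of them are $k$ and $k+tu$, with $t\gtrsim b$ and $t|u|\lesssim\sqrt H$. Expanding $Q(k+tu)-Q(k)=O(H)$ gives $|Q(k,u)|\lesssim H/b$. Therefore
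\[
\bar Q(k):=Q(k)-\frac{Q(k,u)^2}{Q(u)}=\lambda^2+O(H'),\qquad H'=\frac{H^2}{b^2|u|^2}\gtrsim H .
\]
The form $\bar Q$ is positive definite on $\Z^3/\Z u$. For this form, the lattice has covolume $\sim|u|^{-1}$ and is generated by vectors of length $\lesssim1$. By Theorem \ref{tube} with $N=2$, there are $\lessapprox H'|u|$ possible lines. Each line meets $O(1)$ caps. Summing $H^2b^{-2}|u|^{-1}$ over $u$ gives the claim.
\end{proof}

\subsection{Differences with many representations}
For $m\in\Z^3\setminus\{0\}$, let
\begin{align*}
r(m)&=\#\{k\in\A:\ k+m\in\A\},\\
\rho(m)&=\#(\Z^3\cap\mathcal C_m),\qquad\mathcal C_m=\{v:|v|\leq\sqrt H,\ |Q(v,m)|\leq H\}.
\end{align*}
The body $\mathcal C_m$ has thickness $\lesssim H/|m|$. Thus
\begin{equation}\label{rho}
\rho(m)\lesssim H^{3/2},\qquad\text{and}\qquad\rho(m)\lesssim H\quad\text{if }|m|\geq H .
\end{equation}

\begin{lem}\label{diff}
If $|m|\geq\sqrt H$, then $r(m)\lessapprox\rho(m)$.
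\end{lem}

\begin{proof}
We may assume $|m|\lesssim\lambda$. If $k,k+m\in\A$, then $y=k+m/2$ satisfies
\[
|Q(y,m)|\leq3H,\qquad|Q(y)+Q(m)/4-\lambda^2|\leq3H .
\]
Write $Q(y)=Q(y,m)^2/Q(m)+Q^\perp(y)$, where $Q^\perp$ is a sum of two squares of real linear forms. The first term is $O(H)$, so $Q^\perp(y)$ lies in a fixed interval of length $O(H)$. Theorem \ref{tube} with $N=3$ bounds $r(m)$, up to $\lambda^\epsilon$, by the number of $v\in\Z^3$ with $Q^\perp(v)\lesssim H$ and $|Q(v,m)|\lesssim H$. These $v$ lie in a bounded dilate of $\mathcal C_m$, which contains $\lesssim\rho(m)$ lattice points.
\end{proof}

\begin{lem}\label{tail}
For $R\geq2$, the sum of $\rho(m)$ over all $m$ with $0<|m|\leq H^2$ and $\rho(m)\geq R$ is $\lesssim H^6R^{-2}$.
\end{lem}

\begin{proof}
By dyadic summation, it suffices to show that there are $\lesssim H^6R^{-3}$ such $m$. We distinguish cases according to the rank of $\Z^3\cap\mathcal C_m$.

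\emph{Rank 3.} Here $R\lesssim\operatorname{vol}\mathcal C_m\lesssim H^2/|m|$, so $|m|\lesssim H^2/R$.

\emph{Rank 2.} Let $w$ be a primitive normal to the plane spanned by the lattice points. The section $\mathcal C_m\cap w^\perp$ has area $\gtrsim R|w|$. It also has area $\lesssim\min(H,H^{3/2}|w|/|Am\wedge w|)$. Thus $|w|\lesssim H/R$, and $Am$ lies within distance $\lesssim H^{3/2}/(R|w|)$ of the line $\R w$. This radius is $\gtrsim1$, so there are $\lesssim H^5(R|w|)^{-2}$ choices of $m$. Now sum over $w$.

\emph{Rank 1.} The primitive generator $v$ satisfies $|v|\lesssim\sqrt H/R$ and $|Q(v,m)|\lesssim H/R$. So $m$ lies in a slab of thickness $\sim H/(R|v|)\gtrsim1$, which leaves $\lesssim H^5(R|v|)^{-1}$ choices. Now sum over $v$.
\end{proof}

\section{The approach by trilinear restriction}\label{sec:tri}

This section does not use Theorem V. It combines the broad--narrow method \cite{BG} with a high--low argument in the spirit of \cite{GMW}.

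\begin{prop}\label{tri}
Let $5\leq p\leq6$ and $\mathcal R\geq1$, and let $\A'\subset\A$ be $\sqrt H$-separated. Assume that for each $1\leq\beta\leq(\#\A')^{1/2}$, at most $\beta^2$ ordered pairs $(k,k')$ of elements of $\A'$ satisfy
\begin{equation}\label{bad}
0<|k-k'|\leq\lambda/\beta,\qquad r(k-k')>\mathcal R\beta^{5-p}.
\end{equation}
Then $\|f\|_p^p\lessapprox\mathcal R\|f\|_2^p$ for every $f$ with frequencies in $\A'$.
\end{prop}

\begin{proof}
\emph{Step 1. Normalization.}
Fix $\epsilon>0$ and a large dyadic $K$, and cut the shell into $O_K(1)$ small patches. An affine map with $\lambda$-Lipschitz inverse sends the frequencies of a patch to a set $\Xi$ of points $\xi=(\xi',\xi_3)$ such that
\[
\xi'\in[0,1)^2,\qquad|\xi_3-\varphi(\xi')|\lesssim T^{-2},\qquad\text{the $\xi'$ are $\gtrsim T^{-1}$-separated.}
\]
Here $T\leq\sqrt{\lambda/\delta}$, the implicit constants depend only on $Q$, and $\varphi$ vanishes to second order at $0$, with $|D^2\varphi-2\,\mathrm{Id}|\leq K^{-10}$ on $[-1,2]^2$. Parabolic rescaling of a dyadic square $\tau$ of side $1/K$ preserves all these properties, with $T$ replaced by $T/K$.

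Let $u=\sum_{\xi\in\Xi}a_\xi e^{2\pi i\xi\cdot x}$. Since $|u|$ is periodic, we take norms with respect to the mean value $\fint$, and write $|E|$ for the density of a set. Let $u_\tau$ be the part of $u$ with $\xi'\in\tau$, and put $u^*(x)=\sup_{B(x,K^2)}|u|$.

\emph{Step 2. Broad and narrow balls.}
We claim that for $T\geq K$,
\begin{equation}\label{BG}
\|u\|_p\leq C_\epsilon K^\epsilon\Big(\sum_\tau\|u_\tau\|_p^2\Big)^{1/2}+C_K\max_{\tau_1,\tau_2,\tau_3}\Big\|\min_iu_{\tau_i}^*\Big\|_p .
\end{equation}
The maximum is over \emph{transverse} triples, meaning that any three normals to the graph of $\varphi$, one above each $\tau_i$, have determinant $\gtrsim K^{-2}$ in absolute value.

On a ball $B$ of radius $K^2$, call $\tau$ significant if $\|u_\tau\|_{L^p(B)}\geq\frac12K^{-2}\|u\|_{L^p(B)}$. The sum of the significant $u_\tau$ has at least half the norm of $u$. Either three significant squares are transverse, which gives the last term of \eqref{BG}, or all significant squares lie within $O(1/K)$ of a line.

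In the second case, their frequencies lie within $O(K^{-2})$ of a parabolic cylinder. Multiply by a cutoff adapted to $B$ with spectrum in $B(0,K^{-2})$, and apply decoupling for the parabola \cite{BD}, valid as $p\leq6$, together with Fubini's theorem. Averaging over the center of $B$ and using Minkowski's inequality gives the first term of \eqref{BG}.

We will show that, for $\|u\|_2=1$ and a transverse triple,
\begin{equation}\label{level}
|\{\min_iu^*_{\tau_i}>\alpha\}|\lessapprox_K\mathcal R\alpha^{-p}.
\end{equation}
As $|u|\lesssim T$, the last term of \eqref{BG} is then $\lessapprox_K\mathcal R^{1/p}\|u\|_2$. We iterate \eqref{BG} until $T<K$, at which point $\#\Xi\lesssim_K1$. For $K$ large, the accumulated factor $(C_\epsilon K^\epsilon)^{\log T/\log K}$ is at most $T^{2\epsilon}$, and the proposition follows.

\emph{Step 3. A stopping time.}
Write $\alpha=C_1\beta\log\lambda$, where $C_1$ is large in terms of $K$. We may assume $1<\beta\leq(\#\Xi)^{1/2}$, since \eqref{level} is trivial otherwise.

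The \emph{mass} of a square is the sum of $|a_\xi|^2$ over the $\xi'$ in it. We consider dyadic squares down to a side $\sim1/T$ at which each contains at most one $\xi'$. Select the maximal squares of mass at most $\beta^{-2}$. At most $4\beta^2$ squares of any given side are selected, because their parents have mass greater than $\beta^{-2}$. The frequencies left over have $|a_\xi|>1/\beta$, so they contribute at most $\beta\leq\alpha/2$ to each $u^*_{\tau_i}$.

The set in \eqref{level} is therefore covered by $O(\log^3\lambda)$ sets
\[
E=\{\min_iv_i^*\gtrsim C_1\beta\},
\]
where $v_i$ is the part of $u_{\tau_i}$ in the selected squares of one side $1/q_i$. Let $q_0\in[\beta,2\beta)$ be dyadic, and put $q=\max(q_0,q_1,q_2,q_3)\lesssim T$. Then:
\begin{itemize}
\item every $v_i$ has mass at most $\beta^{-2}$ in each dyadic square of side $1/q$;
\item one of them, say $v_1$, involves at most $4\beta^2$ such squares.
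\end{itemize}

\emph{Step 4. Local estimates.}
Choose a weight $w(x)\sim(1+|x|)^{-10}$ of integral $1$ with spectrum in the unit ball, and set
\[
G=\sum_i|v_i|^2*q^{-3}w(\cdot/q).
\]
Multiply $v_i$ by a Schwartz cutoff adapted to $B(x,q)$, with spectrum in $B(0,1/q)$. The spectrum of the product lies within $O(1/q)$ of the graph of $\varphi$ over $\tau_i$. For $i=1$, it has measure $\lesssim\beta^2q^{-3}$. The Cauchy--Schwarz inequality and the trilinear restriction theorem \cite[Theorem 1.16 and Lemma 2.2]{BCT} give, respectively,
\[
|v_1(x)|^2\lesssim\beta^2G(x),\qquad\fint_{B(x,q)}|v_1v_2v_3|\lessapprox_KG(x)^{3/2}.
\]
Both bounds remain true for the $v_i^*$, with constants depending on $K$. Indeed, $v_i^*(x)\lesssim_K\int|v_i(x+y)|(1+|y|)^{-100}dy$, and translating $v_i$ by $y$ multiplies its contribution to $G$ by at most $C(1+|y|)^{10}$.

For $C_1$ large, the first bound shows that $G\geq4$ on the $q$-neighborhood of $E$. Averaging the second bound over $x$ then yields
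\begin{equation}\label{EG}
\beta^3|E|\lessapprox_K\fint\mathbf 1_{G\geq4}\,G^{3/2}.
\end{equation}

\emph{Step 5. Orthogonality.}
The frequencies of $G$ are differences $\xi-\tilde\xi$ of length at most $1/q\leq1/\beta$. The nonzero ones correspond to pairs with $0<|k-k'|\leq\lambda/\beta$. Write $G=\fint G+G'+G''$, where $G'$ collects the pairs satisfying \eqref{bad}.

We have $\fint G\leq1$. Also $|G'|\leq1$, since $G'$ has at most $\beta^2$ terms, each of size at most $\beta^{-2}$. Hence $G\leq2|G''|$ wherever $G\geq4$. By Parseval's identity, the Cauchy--Schwarz inequality and the bound on masses,
\[
\fint|G''|^2\leq\mathcal R\beta^{5-p}\sum_i\ \sum_{\substack{\xi,\tilde\xi\text{ in }v_i\\|\xi-\tilde\xi|\leq1/q}}|a_\xi|^2|a_{\tilde\xi}|^2\lesssim\mathcal R\beta^{3-p}.
\]
With \eqref{EG}, this gives $|E|\lessapprox_K\mathcal R\beta^{-p}$, and \eqref{level} follows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

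Part (ii) follows from Theorem \ref{shell}, since $\|P_{\lambda,\delta}\|_{L^2\to L^\infty}^2=\#\A$. By interpolation with $p=2$ and $p=\infty$, parts (i) and (iii) reduce to the cases $4\leq p\leq5$ and $p=6$. The $p$-th power of the conjectured bound is comparable to $H^{p/2-1}+\lambda^{p-3}\delta^{p/2}$, which is $\sim H^3$ for $p=6$.

\medskip\noindent\emph{Decomposition.}
Following \cite{GMP}, write $P_{\lambda,\delta}=\few+\sum_bP^b$. Here $P^b$ collects the caps with $\sim b$ points, for dyadic $b$ with $1+\lambda\delta^2\ll b\lesssim H$, and $\few$ collects the other caps. Decoupling gives \cite{BD,GM}
\begin{equation}\label{L4}
\|P^b\|_{L^2\to L^4}^4\lessapprox b,\qquad\|\few\|_{L^2\to L^4}^4\lessapprox1+\lambda\delta^2 .
\end{equation}

\medskip\noindent\emph{Caps with many points.}
By Proposition \ref{caps}, $\|P^b\|_{L^2\to L^\infty}\lessapprox H^{3/2}/b$. Hence, for $p\geq4$,
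\begin{equation}\label{many}
\|P^b\|^p_{L^2\to L^p}\lessapprox b\,(H^{3/2}/b)^{p-4}=H^{\frac p2-1}(b/H)^{5-p}.
\end{equation}
This is acceptable for $p\leq5$. It equals $H^3/b$ for $p=6$, which is also acceptable.

\medskip\noindent\emph{Caps with few points.}
If $\delta\geq\lambda^{-1/2}$, then \eqref{L4} and \eqref{count} give
\[
\|\few\|^p_{L^2\to L^p}\lessapprox\lambda\delta^2(\lambda^2\delta)^{\frac{p-4}2}=\lambda^{p-3}\delta^{\frac p2}.
\]
Assume now that $\delta\leq\lambda^{-1/2}$. The frequencies of $\few$ then split into $O(1)$ sets $\A'$ that are $\sqrt H$-separated. Fix $\epsilon>0$ and let $X=C_\epsilon\lambda^\epsilon$ with $C_\epsilon$ large. By Lemma \ref{diff}, $r(m)\leq X\rho(m)$ for every nonzero $m\in\A'-\A'$.

For $p=5$, take $\mathcal R=X^2H^{3/2}$. By \eqref{rho}, no pair satisfies \eqref{bad}. Proposition \ref{tri}, interpolated with \eqref{L4}, shows that $\few$ obeys \eqref{many} with $b=1$ for $4\leq p\leq5$. This proves (i).

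For $p=6$, the hypothesis of (iii) reads $\lambda\leq H^4$. Take $\mathcal R=X^2H^3$. By \eqref{count}, the relevant $\beta$ satisfy $\beta\leq XH^3/2$. If a pair with difference $m$ satisfies \eqref{bad}, then
\[
\rho(m)\geq R:=XH^3/\beta\geq2 .
\]
Moreover $|m|\leq H^2$. Indeed, if $\beta\geq H^2$, then $|m|\leq\lambda/\beta\leq H^2$. If $\beta\leq H^2$, then $\rho(m)\geq XH$, and \eqref{rho} forces $|m|<H$. By Lemma \ref{tail}, the number of such pairs is $\lesssim XH^6R^{-2}=\beta^2/X$. So Proposition \ref{tri} applies and gives $\|\few\|_{L^2\to L^6}^6\lessapprox H^3$. This proves (iii).

\medskip\noindent\emph{Removing the $\epsilon$.}
The statement without loss is in \cite{Pezzi} for $p\leq4$, and in \cite{GMP} for $4<p<5$ and $\delta\geq\lambda^{-1/2}$. Let $4<p<5$ and $\lambda^{-1+\kappa}\leq\delta\leq\lambda^{-1/2}$. By \cite[Proposition 8.2]{GMP}, which holds on every torus, the sum of the $P^b$ with $b\geq H^{1-a}$ obeys Conjecture A without loss if $a>0$ is small enough. For the other $P^b$, and for $\few$, the bound \eqref{many} gains a factor $H^{-a(5-p)}\leq\lambda^{-\kappa a(5-p)}$. This absorbs both $\lambda^\epsilon$ and the dyadic sum. \qed

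\section{Extension to other dimensions}\label{sec:other}

Theorem \ref{shell} settles the case $p=\infty$ of the conjecture of \cite{GM}, with $\epsilon$-loss, in every dimension. In dimension two, it also extends to all tori a range obtained on the square torus by Demeter and Germain \cite{DG}, whose argument we follow.

\begin{thm}
On every flat two-dimensional torus, for $\lambda^{-1}\leq\delta\leq1$ and $2\leq p\leq10$,
\[
\|P_{\lambda,\delta}\|_{L^2\to L^p}\lessapprox(\lambda\delta)^{\frac14-\frac1{2p}}+\lambda^{\frac12-\frac2p}\delta^{\frac12}.
\]
\end{thm}

\begin{proof}
By interpolation we may assume $p\geq6$. The caps have size $\sqrt H\times\delta$, and decoupling gives $\|P^b\|_{L^2\to L^6}^6\lessapprox b^2$. By Theorem \ref{shell}, the caps with $b\lesssim1+H^{3/2}/\lambda$ contribute $\lessapprox H^{(p-6)/2}+H^{p/2}\lambda^{-2}$ to the $p$-th power of the norm. This is acceptable for $p\leq10$.

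In the other caps the lattice points are collinear, with primitive direction $u$ of length $\lesssim\sqrt H/b$. As in Proposition \ref{caps}, $\bar Q(k)=\lambda^2+O(H^2b^{-2}|u|^{-2})$. So the integer $u\wedge k$ takes $\lesssim1+H^2/(\lambda b^2|u|)$ values. Summing over $u$, these caps contain $\lesssim H/b$ points in total. Their contribution is $\lessapprox b^2(H/b)^{(p-6)/2}\lesssim H^{(p-2)/4}$, because $b\lesssim\sqrt H$.
\end{proof}

\end{document}
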